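# Surface groups are stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that fundamental groups of closed orientable surfaces are stable in permutations, and that fundamental groups of all closed hyperbolic surfaces are Hilbert–Schmidt stable. In the operator norm, the winding number is the only obstruction to stability for these groups, and we obtain the optimal square-root estimate. Consequently, orientable surface groups are flexibly stable in the operator norm. We also show that $\mathbb Z^d$ is flexibly stable in the operator norm for every $d$.

## 1. Introduction

Write $[a,b]=aba^{-1}b^{-1}$. The fundamental group of a closed surface of negative Euler characteristic has a presentation with one relator:
$$R=[a_1,b_1]\cdots[a_g,b_g]\quad(g\ge2)\qquad\text{or}\qquad R=[a_1,b_1]c_1^2\cdots c_r^2\quad(r\ge1),\tag{1}$$
according as the surface is orientable or not.

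Let $G_n$ be $\mathrm{Sym}(n)$ with the normalized Hamming metric, or $U(n)$ with the normalized Hilbert–Schmidt norm $\|\cdot\|_2$ or the operator norm $\|\cdot\|_\infty$. Distances between tuples are maxima over the entries. The *defect* of a tuple $u$ in $G_n$ is the distance from $R(u)$ to $1$. The group is *stable* if for every $\varepsilon>0$ there is $\delta>0$, independent of $n$, such that every tuple of defect less than $\delta$ is within $\varepsilon$ of a solution of $R=1$ in the same $G_n$. *Flexible* stability allows $n$ to be enlarged to $(1+\varepsilon)n$. *Very flexible* stability allows any finite enlargement.

### Previous results

The torus group $\mathbb Z^2$ is stable in permutations [AP] and in the Hilbert–Schmidt norm [Gl]. In the operator norm it is not stable [Vo], but the winding number is the only obstruction [GL, ELP]. A quantitative version with exponent $2/15$ is proved in [DHK]. Lubotzky and Salomon [LS] deduced from [GL, ELP] that $\mathbb Z^2$ is flexibly stable in the operator norm, and asked about $\mathbb Z^3$.

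For the groups (1), the best results we know of all enlarge the space.

* Lazarovich, Levit and Minsky [LLM] proved flexible permutation stability in the orientable case. Strict stability is recorded as an open problem in [LLM] and [LS].
* Fournier-Facio and Willett [FW] proved very flexible stability in both unitary norms.
* In the operator norm, the winding number
$$\operatorname{wind}(u)=\tfrac1{2\pi i}\operatorname{Tr}\log R(u),$$
defined when $\|R(u)-1\|_\infty<2$, obstructs stability in the orientable case. This goes back to Kazhdan [Kaz]. Willett [Wi] showed that if it vanishes, or if the surface is non-orientable, then $u$ can be corrected after adding a representation of uncontrolled dimension. He left open whether this summand is needed.

### New results

**Theorem A.** *The fundamental group of every closed orientable surface of genus $g\ge2$ is stable in permutations.*

**Theorem B.** *There is an absolute constant $C$ such that the following hold for every relator (1), every $n$, and every tuple $u$ in $U(n)$.*

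1. *There is a tuple $v$ in $U(n)$ with $R(v)=1$ and $\|v-u\|_2\le C\|R(u)-1\|_2^{1/4}$.*
2. *Suppose the surface is non-orientable, or that $\operatorname{wind}(u)$ is defined and zero. Then there is a tuple $v$ in $U(n)$ with $R(v)=1$ and $\|v-u\|_\infty\le C\|R(u)-1\|_\infty^{1/2}$. The exponent $1/2$ is optimal.*
3. *If $\delta=\|R(u)-1\|_\infty\le1$, then $u$ is within $C\delta^{1/3}$, in operator norm, of the upper left corner of a solution of dimension at most $(1+C\delta^{1/3})n$.*

Thus all the groups (1) are Hilbert–Schmidt stable. In the operator norm the non-orientable ones are stable, and the orientable ones are flexibly stable but not stable.

Theorem B follows from a dimension-free open mapping theorem, which holds at every tuple.

**Theorem C.** *Let $R$ be $R_+=[a,b][c,d]$ or $R_-=[a,b]c^2$, and let $p\in\{2,\infty\}$. Let $u$ be any tuple in $U(n)$ and let $h\in M_n$ be self-adjoint, with $\operatorname{Tr}h=0$ if $R=R_+$. Then there is a tuple $v$ in $U(n)$ with*
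$$R(v)=e^{-ih}R(u),\qquad \|v-u\|_p\le C\|h\|_p^{1/2},$$
*where $C$ is an absolute constant.*

Finally, a short separate argument, based on a known uniqueness theorem, answers the question of [LS].

**Theorem D.** *For every $d$, the group $\mathbb Z^d$ is flexibly stable in the operator norm.*

We do not settle permutation stability for non-orientable surfaces, and we do not claim that the exponent $1/4$ is optimal.

### Methods

For Theorem A we perturb an approximate action so that it fixes a positive proportion of the points. These points then supply the extra room needed by [LLM].

For Theorem C we minimize a smoothed defect plus a penalty for moving. If a substantial defect survives, its gradient almost commutes with the relevant unitaries. A signature count then produces a direction of negative second variation, which is impossible at a minimum. This is a dimension-free, approximate counterpart of the Atiyah–Bott index computation for non-minimal Yang–Mills connections [AB].

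Throughout, $\omega$ is a fixed free ultrafilter on $\mathbb N$.

## 2. Permutations

Let $X_k$ be finite sets with $|X_k|\to\infty$. Let $(X,\mu)$ be their ultraproduct with the Loeb probability measure. In this section a *permutation* of $X$ is an ultraproduct of permutations, and all statements hold modulo null sets. Every measurable set agrees, modulo a null set, with an ultraproduct of subsets. A permutation is *aperiodic on $B$* if almost every point of $B$ has infinite orbit. Here $B$ need not be invariant.

**Lemma 1.** *Let $b$ be a permutation and $B$ a $b$-invariant set.*

1. *For every $j$, $B$ can be partitioned into $j$ invariant sets of equal measure.*
2. *Given finitely many permutations $f$, there is a permutation $z$, supported on $B$ and commuting with $b$, such that every $fz$ is aperiodic on $B$.*
3. *Suppose $b$ is aperiodic on $B$, and $b'$ is aperiodic on a $b'$-invariant set $B'$ of the same measure. Then some permutation maps $B$ to $B'$ and conjugates $b|_B$ to $b'|_{B'}$.*

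*Proof.* Assume $\mu(B)>0$. Represent $b|_B$ by permutations of sets $B_k$, of size $N\to\infty$. Put $T=\lceil N^{1/10}\rceil$ and $M=\lceil N^{2/3}\rceil$. By changing $O(N/T)$ values, cut all cycles to length at most $T$. By discarding at most $MT^2=o(N)$ points, make the number of cycles of each length divisible by $M$. We may therefore assume
$$B_k=Y\times\{1,\dots,M\},\qquad b=b_0\times\mathrm{id}\ \text{ on }B_k,\qquad |Y|\le N^{1/3}.$$
Partitioning the second factor proves (1).

For (2), let $z=\mathrm{id}\times\pi$ on $B_k$, where $\pi\in\mathrm{Sym}(M)$ is uniformly random. If $f_B$ is the first-return map of $f$ to $B_k$, then that of $fz$ is $f_Bz$. Follow the orbit $(y_t,i_t)$ of a given point under $f_Bz$, revealing $\pi$ as needed. As long as $i_0,\dots,i_t$ are distinct, $\pi(i_t)$ is uniform on $M-t$ values. Since $f_B$ is injective, at most $(t+1)|Y|$ of these values give $i_{t+1}\in\{i_0,\dots,i_t\}$. The probability that the orbit has length at most $T$ is thus at most $T^2|Y|/(M-T)=o(1)$. Averaging over the starting point and summing over the finitely many $f$ gives a suitable $\pi$.

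Part (3) is the usual Rokhlin argument. For each fixed $L$, both restrictions can be changed on sets of measure $O(1/L)$ into products of $L$-cycles, and these are conjugate. Let $L\to\infty$ sufficiently slowly along $\omega$. ∎

**Lemma 2.** *Let $b$ be a permutation, $\mathcal F$ a finite set of permutations, $\mu(A_0)>0$ and $\varepsilon>0$. There are $A\subset A_0$ with $\mu(A)>0$ and a $b$-invariant set $B\supset\mathcal FA$ with $\mu(B)\le\varepsilon$.*

*Proof.* Partition $X$ into finitely many $b$-invariant sets of measure at most $\varepsilon/|\mathcal F|$. There is a subset $A\subset A_0$ of positive measure such that each $fA$, for $f\in\mathcal F$, lies in a single part. Let $B$ be the union of these parts. ∎

**Proposition 3.** *Let $W$ be any word, and let permutations $a,b,c_1,\dots,c_r$ satisfy $[a,b]W(c)=1$. For every $\varepsilon>0$, they can each be changed on a set of measure at most $2\varepsilon$ so that the relation still holds and they all fix pointwise a set $A$ with $0<\mu(A)\le\varepsilon$.*

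*Proof.* With $w=W(c)$, the relation reads
$$bab^{-1}=wa.$$
Let $\mathcal F_0$ consist of the inverses of the values of the terminal subwords of $W$, including $1$ and $w^{-1}$. Put $\mathcal F=\mathcal F_0\cup b^{-1}w\mathcal F_0$. This set contains $1$ and $b^{-1}$, and does not depend on $a$.

*Step 1: make the relevant orbits infinite.* By Lemma 2 choose $A_0$ of positive measure and a $b$-invariant set $B_0\supset\mathcal FA_0$ of measure at most $\varepsilon$. By Lemma 1(2), replace $a$ by $az$, where $z$ is supported on $B_0$ and commutes with $b$, so that $a$ becomes aperiodic on $B_0$. This preserves the relation. (The same classical twisting move is used for tracial representations in [GIV].)

Apply Lemma 2 to the new $a$. We obtain $A\subset A_0$ of positive measure and an $a$-invariant set $B\supset\mathcal FA$ of measure at most $\varepsilon$. Since $\mathcal FA\subset B_0$, we may discard the finite orbits from $B$. Thus $a$ is aperiodic on $B$.

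Put $S=A\cup a^{-1}\mathcal F_0A$. Then $S\subset B$. The identity $b^{-1}a^{-1}=a^{-1}b^{-1}w$ shows that $b^{-1}S\subset B$ as well. Hence
$$S\subset B\cap bB.$$

*Step 2: delete $A$.* For a permutation $f$, define $\bar f$ on each $X_k$ by deleting the points of $A$ from the cycles of $f$ and making them fixed points. Then $\bar f^{\pm1}x=f^{\pm1}x$ whenever $x$ and $f^{\pm1}x$ lie outside $A$. Therefore $w'=W(\bar c)$ agrees with $w$ off $\mathcal F_0A$. Off $S$ we have $\bar a=a$ and $w'\bar a=wa$.

Apply Lemma 1(2), with the identity in place of $b$. It gives $z'$ supported on $S\setminus A$ such that $a'=\bar az'$ and $w'a'$ are both aperiodic on $S\setminus A$. Both fix $A$ pointwise.

*Step 3: restore the relation.* Since $a'=a$ off $S\subset B$, the permutation $a'$ preserves $B\setminus A$. It is aperiodic there, because each orbit either meets $S\setminus A$ or is an orbit of $a$. Likewise $w'a'=bab^{-1}$ off $S\subset bB$, so $w'a'$ preserves $bB\setminus A$ and is aperiodic there.

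These two sets have equal measure. By Lemma 1(3) there is a bijection $B\setminus A\to bB\setminus A$ conjugating $a'$ to $w'a'$. Extend it to a permutation $b'$ by the identity on $A$ and by $b$ off $B$. Then $b'a'b'^{-1}=w'a'$, and $(a',b',\bar c)$ has the required properties. ∎

**Proof of Theorem A.** We use [LLM, Theorem 1.1]: for every $\eta>0$, a tuple in $\mathrm{Sym}(n)$ of sufficiently small defect is, after adding at most $\eta n$ common fixed points, within $\eta$ of a solution.

Suppose tuples $u_k$ in $\mathrm{Sym}(X_k)$ have defects tending to zero but stay at distance at least $3\varepsilon$ from all solutions, where $0<\varepsilon<1/2$. Necessarily $|X_k|\to\infty$. Proposition 3 gives tuples $u_k'$ within $2\varepsilon+o(1)$ of $u_k$, of defect $o(1)$, fixing pointwise sets $A_k$ with $0<\lim_\omega|A_k|/|X_k|\le\varepsilon$.

Apply [LLM] to the restriction of $u_k'$ to $X_k\setminus A_k$. It yields a solution at distance $o(1)$ using $o(|X_k|)$ extra points. Take these points from $A_k$, and act trivially on the rest of $A_k$. This is a solution on $X_k$ within $2\varepsilon+o(1)$ of $u_k$, a contradiction. ∎

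## 3. Preliminaries for Theorem C

In Sections 3–6, $R$ is $R_+$ or $R_-$, with $m=4$ or $m=3$ letters respectively. The exponent $q\in\{2,1\}$ is conjugate to $p$. Put $\sigma_j=1$ for all $j$, except that $\sigma_3=-1$ for $R_-$. In these sections $[S,T]$ means $ST-TS$.

Let $\tau$ be the normalized trace on $M_n$, and let $\|x\|_q=\tau(|x|^q)^{1/q}$. For a finite-dimensional Hilbert space $\mathcal H$, put $\operatorname{tr}=\operatorname{Tr}/\dim\mathcal H$ on operators on every power $\mathcal H^j$. Schatten norms of operators between such powers are computed with $\operatorname{tr}$. An operator on $\mathcal H$ acts diagonally on $\mathcal H^j$.

### The second variation

Given unitaries $U_1,\dots,U_m$ on a Hilbert space $\mathcal H$, define maps $\rho_k:\mathcal H^m\to\mathcal H$ by
$$(\rho_kx)_k=\begin{cases}(x_1,\,x_2,\,-U_1x_1,\,-U_2x_2,\,x_3,\,x_4,\,-U_3x_3,\,-U_4x_4)&\text{for }R_+,\\(x_1,\,x_2,\,-U_1x_1,\,-U_2x_2,\,x_3,\,U_3x_3)&\text{for }R_-.\end{cases}$$
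For a self-adjoint operator $D$ on $\mathcal H$, put
$$\partial=\sum_k\rho_k,\qquad Q_D=\frac i2\sum_{k<l}(\rho_l^*D\rho_k-\rho_k^*D\rho_l),\qquad Q=Q_1.\tag{2}$$
The form $Q$ is a cochain version of the intersection form; compare [Go].

In the application, $\mathcal H=M_n$ with $\langle x,x'\rangle=\tau(x'^*x)$. Fix $v\in U(n)^m$. Let $g_j$ be the value at $v$ of the part of $R$ preceding the first occurrence of the $j$th letter. For a self-adjoint tuple $x$, set
$$v_j(t)=g_j^*e^{itx_j}g_jv_j.\tag{3}$$
Moving the exponentials to the left gives
$$R(v(t))=\Big(\prod_ke^{it\rho_kx}\Big)R(v),$$
where $U_j=\operatorname{Ad}w_j$ for certain unitaries $w_j$ depending only on $v$.

For small $t$, write the product as $e^{iZ(t)}$, with $Z$ smooth and $Z(0)=0$. For $R_+$ we have $\operatorname{Tr}Z(t)=0$, because $\det R_+=1$. The Baker–Campbell–Hausdorff formula gives $Z'(0)=\partial x$ and $Z''(0)=i\sum_{k<l}[\rho_kx,\rho_lx]$. Hence, for $y=y^*$ and the self-adjoint operator $D=[y,\cdot\,]$ on $\mathcal H$,
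$$\tau(yZ''(0))=\langle Q_Dx,x\rangle.\tag{4}$$

### Logarithms

The next lemma is a weak form of Thompson's exponential formula [Th].

**Lemma 4.** *For self-adjoint matrices $h,Z$, there is $h'$ in the convex hull of the unitary conjugates of $h+Z$ such that $e^{ih'}=e^{iZ}e^{ih}$.*

*Proof.* The analytic path $W(t)=e^{itZ}e^{ith}$ satisfies $W'=iAW$, where $A(t)=e^{itZ}(h+Z)e^{-itZ}$. By Rellich's theorem it has an analytic orthonormal eigenbasis $\xi_j(t)$, with eigenvalues $e^{i\theta_j(t)}$ and $\theta_j(0)=0$. Differentiating gives $\theta_j'=\langle A\xi_j,\xi_j\rangle$.

The diagonal of a matrix is an average of its unitary conjugates. So $\operatorname{diag}(\theta_j'(t))$ lies in the stated convex hull. Integrate over $[0,1]$ and conjugate to the basis $\xi_j(1)$. ∎

### Smoothing the norm

For the operator norm we use the resolvent barrier of [BSS].

**Lemma 5.** *For $\varepsilon>0$ there is a smooth convex function $N_\varepsilon$ on the real Hilbert space $M_n$, invariant under unitary conjugation, such that:*

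1. $\|x\|_p\le N_\varepsilon(x)\le\|x\|_p+2\varepsilon$;
2. $|N_\varepsilon'(x)z|\le\|z\|_p$;
3. *its Hessian $K\ge0$ satisfies $(n^{-2}\operatorname{Tr}_{\mathbb R}K^q)^{1/q}\le8/\varepsilon$ everywhere.*

*Proof.* Property (2) follows from (1) and convexity. For $p=2$, take $N_\varepsilon(x)=(\|x\|_2^2+\varepsilon^2)^{1/2}$, whose Hessian is at most $1/\varepsilon$.

For $p=\infty$, let $\tilde x=\begin{pmatrix}0&x\\x^*&0\end{pmatrix}$, use the normalized trace $\tau$ of $M_{2n}$, and put
$$N_\varepsilon(x)=\min_{\zeta>\|x\|_\infty}\Big(\zeta+\varepsilon^2\tau\big((\zeta-\tilde x)^{-1}\big)\Big).$$
The expression is jointly convex. As a function of $\zeta$, it has positive second derivative and tends to infinity at both ends. So $N_\varepsilon$ is convex, and it is smooth by the implicit function theorem. Taking $\zeta=\|x\|_\infty+\varepsilon$ gives (1).

At the minimizing $\zeta$, the resolvent $G=(\zeta-\tilde x)^{-1}$ satisfies $\tau(G^2)=\varepsilon^{-2}$, and hence $\tau(G)\le\varepsilon^{-1}$. Freezing $\zeta$ gives an upper bound for $N_\varepsilon$ that touches it at $x$. Therefore
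$$N_\varepsilon''(x)[z,z]\le2\varepsilon^2\tau(G^2\tilde zG\tilde z).$$
Diagonalizing $G$ shows that the positive form $Y\mapsto\tau(G^2YGY)$ on self-adjoint $2n\times2n$ matrices has trace $\operatorname{Tr}(G^2)\operatorname{Tr}(G)\le4n^2\varepsilon^{-3}$. Since $z\mapsto\tilde z$ is a real isometry, (3) follows. ∎

## 4. A signature estimate

Let $\mathcal M$ be a von Neumann algebra with a faithful normal tracial state $\phi$. Extend $\phi$ to matrices over $\mathcal M$ by summing over the diagonal. Given unitaries $U_1,\dots,U_4\in\mathcal M$, define $\partial$ and $Q$ by (2), for $R_+$.

**Lemma 6.** *If a projection $E\in M_4(\mathcal M)$ satisfies $\partial E=0$ and $EQE\ge0$, then $\phi(E)\le2$.*

*Proof.* For an invertible $S$ with $\operatorname{Re}S\ge0$, the principal logarithm is defined. Put
$$\Theta(S)=\operatorname{Im}\phi(\log S).$$
This function is continuous, and is additive over the diagonal blocks of a block triangular matrix. Along a smooth path of such elements, the Cauchy formula and the trace property give
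$$\tfrac d{dt}\phi(\log S_t)=\phi(S_t^{-1}S_t').\tag{5}$$

It follows that $\Theta(g^*Sg)=\Theta(S)$ whenever $g$ is joined to $1$ by a smooth path of invertibles, since the derivative (5) is then real. If $\operatorname{Re}S$ is invertible, take $g=(\operatorname{Re}S)^{-1/2}$. Then $g^*Sg=1+iY$ with $Y=Y^*$, so $\Theta(S)=\phi(\arctan Y)$. By continuity we get, in general,
$$|\Theta(S)|\le\tfrac\pi2\phi(1).\tag{6}$$
The same holds in every corner algebra.

Now let
$$B=1+\sum_{k<l}\rho_k^*\rho_l=\tfrac12\partial^*\partial+iQ.$$
We claim that $B$ is invertible and $\Theta(B)=0$. It is block upper triangular, with two $2\times2$ diagonal blocks. The first block is the value at $t=1$ of
$$B_t=\begin{pmatrix}t(1-U_1)&U_1^*+t^2(1-U_1)^*(1-U_2)\\-U_1&t(1-U_2)\end{pmatrix}.$$
We have the factorization
$$B_t=\begin{pmatrix}1&t(1-U_1^*)\\0&1\end{pmatrix}\begin{pmatrix}0&U_1^*\\-U_1&0\end{pmatrix}\begin{pmatrix}1&-tU_1^*(1-U_2)\\0&1\end{pmatrix},$$
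so $B_t$ is invertible. With $\partial_0=(1-U_1,\ 1-U_2)$ and $0\le t\le1$,
$$B_t+B_t^*=t^2\partial_0^*\partial_0+(t-t^2)\operatorname{diag}\big(|1-U_1|^2,|1-U_2|^2\big)\ge0.$$
The two unipotent factors contribute zero to (5), so $\Theta(B_1)=\Theta(B_0)$. Since $B_0^2=-1$, we have $\log B_0=\frac\pi2B_0$, which has trace zero. The second block is treated in the same way, and the claim follows.

For small $\eta>0$, the element $S=B+i\eta$ is invertible. Its real part is nonnegative and annihilates $E$. Relative to $E$ and $1-E$ it therefore has the form
$$S=\begin{pmatrix}iA&Y\\-Y^*&*\end{pmatrix},\qquad A=EQE+\eta E\ge\eta E.$$
For $g=\begin{pmatrix}1&-(iA)^{-1}Y\\0&1\end{pmatrix}$ we obtain $g^*Sg=iA\oplus S'$, where $S'$ is invertible and $\operatorname{Re}S'\ge0$. By (6),
$$\Theta(B+i\eta)=\tfrac\pi2\phi(E)+\Theta(S')\ge\tfrac\pi2\phi(E)-\tfrac\pi2\big(4-\phi(E)\big).$$
Letting $\eta\to0$ gives $\phi(E)\le2$. ∎

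## 5. Negative directions

All objects in this section are sequences, and we suppress the index.

**Proposition 7.** *Let $\mathcal H$ be finite-dimensional Hilbert spaces with unitaries $U_1,\dots,U_m$ and self-adjoint operators $D$. Let $s>0$ tend to zero. Suppose*
$$\|D\|_q\le2,\qquad\operatorname{tr}(D_+^q)\ge\tfrac18,\qquad\|U_jDU_j^*-\sigma_jD\|_q=o(s).$$
*Then there are positive operators $\Gamma$ on $\mathcal H^m$ with*
$$\|\Gamma\|_p=O(1),\qquad\|\partial\Gamma\partial^*\|_p=O(s^2),\qquad\lim_\omega\operatorname{tr}(\Gamma Q_D)<0.$$

*Proof.* Write $S\approx T$ if $\|S-T\|_q\to0$. We first treat $R_+$.

*Step 1: a limiting trace.* Let $\mathcal A$ be the unital C\*-algebra of norm-bounded sequences $S$ of operators on $\mathcal H$ with $[S,D]\approx0$. It contains the $U_j$. Define a state on $\mathcal A$ by
$$\phi(S)=\lim_\omega\frac{\operatorname{tr}(D_+^qS)}{\operatorname{tr}(D_+^q)}.$$
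For every unitarily invariant norm one has [Bh, Theorem X.2.1]
$$\big\||X|-|Y|\big\|^2\le2\|X+Y\|\,\|X-Y\|.$$
Hence $SD_+S^*\approx D_+$ for every unitary $S\in\mathcal A$. By Hölder's inequality, $\|SD_+^qS^*-D_+^q\|_1\to0$. Thus $\phi$ is a trace. Let $\mathcal M$ be the von Neumann algebra generated by its GNS representation.

*Step 2: an approximate kernel of $\partial$.* Put
$$V=\partial^*(s^2+\partial\partial^*)^{-1/2},\qquad P=1-VV^*=s^2(s^2+\partial^*\partial)^{-1}.$$
Then $\|V\|_\infty\le1$, $0\le P\le1$ and $\|\partial P\|_\infty\le s$.

The entries of $V$ belong to $\mathcal A$. Indeed, $V$ is a corner of $f(X)$, where $X=\begin{pmatrix}0&\partial^*\\\partial&0\end{pmatrix}$ and
$$f(x)=\frac x{\sqrt{s^2+x^2}}=\frac2\pi\int_0^\infty\operatorname{Re}\frac1{x+i\sqrt{s^2+t^2}}\,dt.$$
The resolvent identity gives
$$\|[f(X),D]\|_q\le\frac2\pi\int_0^\infty\frac{\|[X,D]\|_q}{s^2+t^2}\,dt=\frac{\|[X,D]\|_q}s\longrightarrow0.$$

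Let $T=PQP\in M_4(\mathcal A)$, and let $T_-\ge0$ be its negative part. In $M_4(\mathcal M)$ we have
$$\partial P=0,\qquad\phi(P)=4-\phi(V^*V)\ge3.$$
If $T_-$ vanished in $M_4(\mathcal M)$, the support projection $E$ of $P$ would satisfy $\partial E=0$, $EQE\ge0$ and $\phi(E)\ge3$. This contradicts Lemma 6. Hence $\phi(T_-^3)>0$.

*Step 3: the operator $\Gamma$.* Let $\Lambda=D_+$ if $q=2$, and $\Lambda=1_{(0,\infty)}(D)$ if $q=1$. In both cases $\|\Lambda\|_p\le2$ and $\Lambda D=D\Lambda=D_+^q$. Set
$$\Gamma=PT_-\Lambda T_-P.$$
The two required norm bounds are immediate. Since $[PT_-,D]\approx0$, we also have
$$\|[\Gamma,D]\|_1\to0.\tag{7}$$
Using $Q_D\approx QD$ and Hölder's inequality,
$$\operatorname{tr}(\Gamma Q_D)=\operatorname{tr}(\Lambda T_-TT_-D)+o(1)=-\operatorname{tr}(D_+^qT_-^3)+o(1).$$
The limit is at most $-\phi(T_-^3)/8<0$. This proves the proposition for $R_+$.

*Step 4: the word $R_-$.* We pass to the orientation double cover, by an explicit formula. Put $F=U_3$, so that $FDF^*\approx-D$. The four unitaries
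$$U_1,\quad U_2,\quad FU_2^*F^*,\quad FU_1^*F^*$$
satisfy the hypotheses for $R_+$. Denote their maps $\rho_k$ by $\alpha_1,\dots,\alpha_8$, and their other operators by $\partial'$, $Q_D'$ and $\Gamma'$. With $\beta=\alpha_5+\dots+\alpha_8$, define $L:\mathcal H^4\to\mathcal H^3$ by
$$L=(\alpha_1-F^*\alpha_8,\ \ \alpha_2-F^*\alpha_7,\ \ F^*\beta).$$
Direct substitution gives
$$\rho_kL=\alpha_k-F^*\alpha_{9-k}\quad(k\le4),\qquad\rho_5L=F^*\beta,\qquad\rho_6L=\beta.$$
In particular $\partial L=\partial'$.

Insert these expressions into $L^*Q_DL$, and sort the terms by how many of the two factors carry the displayed $F^*$.

* The terms with none are exactly the terms $k<l$ of $Q_D'$ with $k\le4$.
* Among the terms with two, those involving $\rho_5$ pair $F^*\beta$ with $-F^*\beta$, and cancel. The others give the terms $5\le k<l$ of $Q_D'$, up to $\approx$, because the reversal of order compensates for $FDF^*\approx-D$.
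* The terms with one sum, up to $\approx$, to $YD$, where $Y$ is norm-bounded and $YD\approx-DY$.

Thus $L^*Q_DL\approx Q_D'+YD$. By (7),
$$\operatorname{tr}(\Gamma'YD)=\operatorname{tr}(D\Gamma'Y)=\operatorname{tr}(\Gamma'DY)+o(1)=-\operatorname{tr}(\Gamma'YD)+o(1).$$
So this trace tends to zero, and $\Gamma=L\Gamma'L^*$ has the required properties. ∎

## 6. Proof of Theorem C

Fix a target $\gamma\in U(n)$. Call a pair $(u,h)$ *admissible* if $u\in U(n)^m$, $h=h^*$, $R(u)=e^{ih}\gamma$, and, in the case of $R_+$, $\operatorname{Tr}h=0$.

**Proposition 8.** *There is an absolute constant $C_0$ such that, if $(u,h)$ is admissible and $0<\delta=\|h\|_p\le1$, then some admissible $(v,h')$ satisfies*
$$\|h'\|_p\le\delta/2,\qquad\|v-u\|_p\le C_0\sqrt\delta.$$

*Proof.* For $0<\lambda\le1/2$, put
$$\varepsilon=\delta/16,\qquad\theta=\lambda\sqrt\delta,\qquad r=\sqrt\delta/\lambda.$$
Minimize
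$$\Psi(v,h')=N_\varepsilon(h')+\theta\sum_{j=1}^mN_r(v_j-u_j)$$
over admissible pairs. A minimum exists, because the admissible set is closed and $\Psi$ is coercive. Let $(v,h')$ attain it. Since $\Psi(u,h)\le\delta+2\varepsilon+8\theta r\le10\delta$, we have
$$\|v-u\|_p\le10\sqrt\delta/\lambda.$$
It suffices to show that $\|h'\|_p\le\delta/2$ whenever $\lambda$ is below some absolute constant.

Suppose not. Then there is a sequence of examples, with $n,\gamma,u,h$ varying, in which $\lambda\to0$ and $\|h'\|_p>\delta/2$.

*The gradient is far from the scalars.* Let $y=y^*$ be the gradient at $h'$ of $N_\varepsilon$ restricted to self-adjoint matrices. By Lemma 5, $\|y\|_q\le1$. By convexity,
$$\tau(yh')\ge N_\varepsilon(h')-N_\varepsilon(0)\ge\|h'\|_p-2\varepsilon\ge\tfrac34\|h'\|_p.\tag{8}$$

Vary $v$ as in (3). By Lemma 4 there is an admissible pair $(v(t),h'(t))$ with $N_\varepsilon(h'(t))\le N_\varepsilon(h'+Z(t))$. Therefore the smooth function
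$$f(t)=N_\varepsilon(h'+Z(t))+\theta\sum_jN_r(v_j(t)-u_j)$$
has a local minimum at $0$.

The equation $f'(0)=0$ gives $|\tau(y\,\partial x)|\le\theta\sum_j\|x_j\|_p$ for all self-adjoint tuples $x$. Since $\partial x=\sum_j(1-\sigma_jU_j)x_j$, duality yields
$$\|w_jyw_j^*-\sigma_jy\|_q\le\theta.\tag{9}$$

For $R_+$, we have $\tau(h')=0$, so (8) gives $\|y-\tau(y)\|_q\ge3/4$. For $R_-$, (8) gives $\|y\|_q\ge3/4$, while (9) with $j=3$ gives $|\tau(y)|\le\theta/2\le1/4$. In both cases $\|y-\tau(y)\|_q\ge1/2$.

Let $D=[y,\cdot\,]$ on $\mathcal H=M_n$. Its eigenvalues are the differences $y_k-y_l$ of the eigenvalues of $y$. Hence $\|D\|_q\le2$, and Jensen's inequality gives
$$\operatorname{tr}(D_+^q)=\frac1{2n^2}\sum_{k,l}|y_k-y_l|^q\ge\tfrac12\|y-\tau(y)\|_q^q\ge\tfrac18.$$
Put $s=\sqrt{\lambda\delta}$, which tends to zero. By (9),
$$\|U_jDU_j^*-\sigma_jD\|_q\le2\theta=2\sqrt\lambda\,s=o(s).$$
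So Proposition 7 applies and gives operators $\Gamma$.

*The second-order condition.* A real quadratic form on the self-adjoint matrices defines, by complexification, a self-adjoint operator on $\mathcal H$ with the same eigenvalues. Let $K$ be the operator obtained from the Hessian of $N_\varepsilon$ at $h'$. By Lemma 5,
$$\|K\|_q\le8/\varepsilon=128/\delta.$$

Let $H_j$ be the operator obtained from the form
$$x_j\longmapsto\tfrac{d^2}{dt^2}\big|_{t=0}N_r(v_j(t)-u_j).$$
This form has two parts. The first is the Hessian of $N_r$ composed with the real isometry $x_j\mapsto v_j'(0)$, and has $q$-norm at most $8/r$. The second is the derivative of $N_r$ applied to $v_j''(0)=-g_j^*x_j^2g_jv_j$. It equals $\tau(y'x_j^2)$ for some self-adjoint $y'$ with $\|y'\|_q\le1$. Its operator, $x\mapsto\frac12(y'x+xy')$, has $q$-norm at most $1$. Thus $H=\theta\bigoplus_jH_j$ satisfies
$$\|H\|_q\le4\theta(8/r+1)\le36\lambda.$$

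By (4), the inequality $f''(0)\ge0$ says that $Q_D+\partial^*K\partial+H$ is nonnegative on self-adjoint tuples. This operator preserves self-adjoint tuples, so it is positive on all of $\mathcal H^m$. Taking its trace against $\Gamma$ gives
$$0\le\operatorname{tr}(\Gamma Q_D)+\|\partial\Gamma\partial^*\|_p\|K\|_q+\|\Gamma\|_p\|H\|_q=\operatorname{tr}(\Gamma Q_D)+O(\lambda),$$
since $s^2/\delta=\lambda$. This contradicts $\lim_\omega\operatorname{tr}(\Gamma Q_D)<0$. ∎

To prove Theorem C, take $\gamma=e^{-ih}R(u)$. If $\|h\|_p\le1$, iterate Proposition 8. The displacements are bounded by a geometric series, so the tuples converge to some $v$ with
$$R(v)=\gamma,\qquad\|v-u\|_p\le\frac{C_0}{1-2^{-1/2}}\|h\|_p^{1/2}.$$
If $\|h\|_p>1$, divide $h$ into equal parts of norm at most $1$ and apply the first case repeatedly. The resulting $v$ satisfies $\|v-u\|_p\le2$, as do any two tuples of unitaries. ∎

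## 7. Proof of Theorem B

Each relator (1) is $R_+$ or $R_-$ followed by a word in other letters. By keeping those letters fixed, Theorem C applies to (1) with the same constant.

Write $R(u)=e^{ih}$ with the spectrum of $h$ in $(-\pi,\pi]$, and let $\delta=\|R(u)-1\|_p$. We may assume $\delta>0$. Then $\|h\|_p\le\frac\pi2\delta$. In the non-orientable case, Theorem C gives all three estimates at once.

In the orientable case $\det R(u)=1$, so $\operatorname{Tr}h=2\pi k$ for an integer $k$ with $|k|\le n\delta/4$.

**(1)** Choose a projection $E$ of rank $|k|$ commuting with $h$. Then $h-2\pi\operatorname{sgn}(k)E$ is another logarithm of $R(u)$. It is traceless and has $2$-norm at most $\frac\pi2\delta+\pi\sqrt\delta$. Apply Theorem C.

**(2)** Here $k=\operatorname{wind}(u)=0$, so Theorem C applies directly.

**(3)** Let $\ell=\lceil3\delta^{-2/3}\rceil$. Let $a_1,b_1$ be the $\ell\times\ell$ clock and shift matrices, ordered so that their group commutator is $e^{-2\pi i\operatorname{sgn}(k)/\ell}$. Send the other generators to $1$. As in [LS], add $|k|$ copies of this tuple to $u$. This adds $O(\delta^{1/3}n)$ dimensions, and gives a tuple with winding number zero and defect $O(\delta^{2/3})$. Apply (2).

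**Optimality in (2).** Let $X,Y,Z$ be the Pauli matrices. Take $a_1=e^{itX}$ and $b_1=e^{itY}$, all other $a_i,b_i$ equal to $1$, and all $c_i=X$. The defect is $O(t^2)$.

Suppose $\|v-u\|_\infty\le\eta t$, with $\eta\le1$. Expand $R(v)$, and use $\tau(Z(XE+EX))=0$ for every matrix $E$. This gives
$$\tau(ZR(v))=-2it^2+O(\eta t^2+t^3).$$
For a sufficiently small fixed $\eta$ and all small $t$, this is nonzero, so $R(v)\ne1$. The distance to the solutions is therefore at least $\eta t$. ∎

## 8. Proof of Theorem D

Let $\mathcal Q=\prod_\omega M_{n_k}$ be a norm ultraproduct of matrix algebras. We use the following uniqueness theorem of Lin [Li], in the ultraproduct form given by Hua and White [HW]:

> Two unital \*-homomorphisms $C(\mathbb T^d)\to\mathcal Q$ that induce the same faithful trace and the same map on $K_0$ are unitarily conjugate.

The statement in [HW] assumes fullness, and agreement on $K_0$ with finite coefficients. Fullness follows from faithfulness of the trace. Agreement with finite coefficients follows because $K_1(C(\mathbb T^d))$ is torsion-free.

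Suppose flexible stability fails for some $\varepsilon>0$. A sequence of counterexamples with commutators tending to zero defines a unital \*-homomorphism $\varphi:C(\mathbb T^d)\to\mathcal Q$. By compactness, their dimensions $n$ tend to infinity.

The group $K_0(C(\mathbb T^d))$ has a basis consisting of $[1]$ and the Bott classes $\beta_I$, where $I\subset\{1,\dots,d\}$ is nonempty and of even size. Ranks embed $K_0(\mathcal Q)$ in the ultrapower of $\mathbb Z$, so $\varphi_*\beta_I$ is represented by a sequence of integers $N_I$. Every trace on $C(\mathbb T^d)$ vanishes on $\beta_I$. Hence $N_I=o(n)$ along $\omega$.

Split $I$ into pairs. Let each pair of coordinates act by clock and shift matrices on its own factor of $(\mathbb C^\ell)^{\otimes|I|/2}$, and let the remaining coordinates act trivially. As $\ell\to\infty$, this tuple asymptotically commutes. Its invariant on $\beta_J$ is zero for $J\not\subset I$. Its invariant on $\beta_I$ is $\pm1$, by the two-dimensional computation [EL] and multiplicativity under tensor products. Exchanging the first pair reverses the sign.

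Add $|N_I|$ copies of this tuple with the appropriate sign, where $\ell\to\infty$ so slowly that $|N_I|\ell^d=o(n)$. This cancels $N_I$. Do this for every $I$, in order of decreasing size, recomputing the invariants after each addition. All Bott invariants then vanish, and only $o(n)$ dimensions have been added.

Next add $\lfloor\varepsilon n/2\rfloor$ point evaluations that equidistribute in $\mathbb T^d$. The resulting homomorphism has faithful trace and still annihilates every $\beta_I$. There are direct sums of point evaluations with the same dimensions and the same limiting trace, and they induce the same map on $K_0$.

By the uniqueness theorem, the enlarged tuples are within $o(1)$ of commuting tuples along $\omega$. Their dimensions are at most $(1+\varepsilon)n$. This contradicts the choice of the counterexamples. ∎
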